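\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark} \newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\ind}{\mathrm{ind}}

\title{Malle's upper bound and Galois extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a number field, $G$ a nontrivial finite group, and $p$ the least prime dividing $|G|$. We show that $k$ has $O_{[k:\Q],G,\epsilon}(X^{\frac{p}{(p-1)|G|}+\epsilon})$ Galois extensions with group $G$ and discriminant at most $X$. This is the exponent predicted by Malle, and it replaces an exponent of order $|G|^{-1/2}$ due to Lemke Oliver. We deduce that for each $n\geq 2$, the Galois extensions of all degrees at least $n$ together number $X^{1/\lceil n/2\rceil+o(1)}$. The main step is to derive from Vojta's height inequality, recently proved by OpenAI, that only $O_{n,\epsilon}(N^\epsilon)$ fields of degree $n$ are unramified outside $N$. This also gives Malle's upper bound for every transitive permutation group, and the $\ell$-torsion conjecture for class groups.
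\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field. We regard all number fields as subfields of $\Qbar\subset\mathbb{C}$, and we write $\widetilde K$ for the normal closure of an extension $K/k$. For $X\geq1$ and $n\geq1$, put
\begin{align*}
\cF^{\Gal}_{k,\geq n}(X)&:=\{K/k\text{ Galois}: [K:k]\geq n,\ |\Disc(K)|\leq X\},\\
\cF^{\mathrm{nc}}_{k,\geq n}(X)&:=\{K/k: [\widetilde K:k]\geq n,\ |\Disc(\widetilde K)|\leq X\}.
\end{align*}
Lemke Oliver \cite[Theorems 1.1 and 1.2]{LO} proved that when $n=1$, both sets have size asymptotic to $c_kX$, with the main term coming from quadratic extensions. His proof shows that the extensions of degree at least $5$ contribute $O_{k,\epsilon}(X^{5/12+\epsilon})$. However large $n$ is taken, his estimates leave a remainder of at least $X^{1/3}$, which arises from degrees comparable to $\log X$.

We determine the true exponent for every $n$.

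\begin{theorem}\label{thm:tail}
Let $k$ be a number field, $n\geq2$, and $\epsilon>0$. Then
\[
X^{\frac{1}{\lceil n/2\rceil}}\ll_{k,n}\#\cF^{\Gal}_{k,\geq n}(X)\leq\#\cF^{\mathrm{nc}}_{k,\geq n}(X)\ll_{[k:\Q],n,\epsilon}X^{\frac{1}{\lceil n/2\rceil}+\epsilon},
\]
where the upper bound holds for all $X\geq1$ and the lower bound for all large $X$.
\end{theorem}

Thus both counting functions are given, to within any fixed power of $X$, by an explicit finite list of Galois groups. For example, we can now tell them apart.

\begin{corollary}\label{cor:sextic}
There is a constant $c>0$ such that the number of nonabelian Galois extensions $K/\Q$ with $|\Disc(K)|\leq X$ is asymptotic to $cX^{1/3}$, and
$\#\cF^{\mathrm{nc}}_{\Q,\geq1}(X)-\#\cF^{\Gal}_{\Q,\geq1}(X)\sim3cX^{1/3}$.
\end{corollary}

As in \cite{LO}, the heart of the matter is a bound for a single group. Let $\cF_k(X;G)$ be the set of Galois extensions $K/k$ with $\Gal(K/k)\simeq G$ and $|\Disc(K)|\leq X$. Ellenberg and Venkatesh \cite{EV} bounded its size by $O_{k,G,\epsilon}(X^{3/8+\epsilon})$ for $|G|\geq5$. Lemke Oliver \cite[Theorems 1.4 and 1.5]{LO} obtained the exponent $4/\sqrt{|G|}$, and the exponent $c_0/\sqrt{|G|}+\epsilon$ with $c_0=3.045\dots$ if the implied constant may depend on $k$. We obtain the exponent conjectured by Malle \cite{Malle}.

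\begin{theorem}\label{thm:galois}
Let $G$ be a nontrivial finite group and $p$ the least prime dividing $|G|$. For every number field $k$, every $X\geq1$, and every $\epsilon>0$,
\[
\#\cF_k(X;G)\ll_{[k:\Q],G,\epsilon}X^{\frac{p}{(p-1)|G|}+\epsilon}.
\]
\end{theorem}

By work of Wright \cite{Wright}, the cyclic group of each order attains this exponent. Theorem~\ref{thm:galois} follows from a bound for fields with prescribed ramification, which is a form of Duke's discriminant multiplicity conjecture \cite{Duke}.

\begin{theorem}\label{thm:multiplicity}
For all integers $n,N\geq1$ and every $\epsilon>0$, there are $O_{n,\epsilon}(N^\epsilon)$ number fields of degree $n$ that are unramified at every prime not dividing $N$.
\end{theorem}

This statement is known to have strong consequences; see \cite{Duke,PTW}. For a transitive group $G\leq S_n$ with $n\geq2$, let $\cF_{n,k}(X;G)$ be the set of degree $n$ extensions $K/k$ with $|\Disc(K)|\leq X$ and $\Gal(\widetilde K/k)\simeq G$ as permutation groups. Let $\ind(g)$ be $n$ minus the number of cycles of $g$, and let $\ind(G):=\min_{g\neq1}\ind(g)$.

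\begin{corollary}\label{cor:malle}
Let $k$ be a number field of degree $d$, and let $\epsilon>0$.
\begin{enumerate}[(i)]
\item For every transitive $G\leq S_n$, we have $\#\cF_{n,k}(X;G)\ll_{d,n,\epsilon}X^{1/\ind(G)+\epsilon}$. In particular, $k$ has $O_{d,n,\epsilon}(X^{1+\epsilon})$ extensions of degree $n$ and discriminant at most $X$.
\item For every $\ell\geq1$, we have $|\Cl(k)[\ell]|\ll_{d,\ell,\epsilon}|\Disc(k)|^\epsilon$.
\item Suppose that the elements of index $\ind(G)$ in $G$ commute with one another, and that $\cF_{n,k}(X;G)$ is nonempty for some $X$. Then $\#\cF_{n,k}(X;G)\sim cX^{1/\ind(G)}(\log X)^{b-1}$ for some $c>0$ and $b\geq1$.
\end{enumerate}
\end{corollary}

Part (i) is the upper bound in the weak form of Malle's conjecture. It was known for nilpotent groups and various other families \cite{KM,Alberts,ALOWW}. For general extensions of degree $n$, Lemke Oliver and Thorne \cite{LOT} obtained the exponent $O((\log n)^2)$. Part (ii) is the $\ell$-torsion conjecture, which goes back to Brumer and Silverman \cite{BS}; for power savings over the trivial exponent $1/2$, see \cite{BSTTTZ,FSW}. Part (iii) uses the inductive method of \cite{ALOWW}. It applies, for example, to $\mathrm{SL}_2(\mathbb{F}_q)$ with $q$ odd in its regular representation, over any field over which that group occurs.

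All of these results rest on one deep input: Vojta's height inequality for algebraic points of bounded degree, conjectured in \cite{Vojta} and proved in a recent preprint of OpenAI \cite[Theorem A]{OAI}. We need only the case with no boundary divisor, stated as Theorem~\ref{thm:vojta} below, and we use it as a black box. Our contribution is the passage from that inequality to Theorem~\ref{thm:multiplicity}.

Vojta's inequality gives no uniformity in the degree, so Theorem~\ref{thm:tail} needs a second ingredient. This is the following bound, which has no implied constant and does not use Vojta's inequality. It may be compared with the bound $e^{d|G|}(2d|G|^2)^{O(d\sqrt{|G|})}X^{6/\sqrt{|G|}}$ for a single group in \cite[Theorem 1.3]{LO}.

\begin{theorem}\label{thm:uniform}
There is an absolute constant $n_0$ such that for every number field $k$, every $n\geq n_0$, and every $X\geq1$,
\[
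\#\cF^{\mathrm{nc}}_{k,\geq n}(X)\leq X^{1/\sqrt n}.
\]
If the exponent $1/\sqrt n$ is replaced by $n^{-1/4}$, then the proof uses the Feit--Thompson theorem but not the classification of finite simple groups.
\end{theorem}

The weaker exponent suffices for Theorem~\ref{thm:tail}. Combined with \cite[Theorem 1.7]{LO}, it also recovers the asymptotic $c_kX$ without either Vojta's inequality or the classification. In \cite{LO}, the classification was expected to be unavoidable for this.

\begin{remark}
We give no way to compute the implied constant in Theorem~\ref{thm:multiplicity}. Outside the setting of Corollary~\ref{cor:malle}(iii), we do not replace $X^\epsilon$ by a power of $\log X$. Nor do we prove a lower bound for general $G$, which would settle the inverse Galois problem.
\end{remark}

Several of our tools have a history. Counting fields through short lattice vectors is the method of \cite{EV,LOT}, and the lattices we use are global versions of the tuning modules of Wood and Yasuda \cite{WY}. Silverman \cite{Silverman} showed how Vojta's inequality on a blowup controls common divisors. The use of high powers of a variety to obtain uniform bounds goes back to Caporaso, Harris, and Mazur \cite{CHM}. Other applications of \cite{OAI} appear in \cite{EC,Torus}; the first of these also blows up a diagonal to detect closeness at the real place.

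\section{Preliminary reductions and a clustering strategy}\label{sec:reductions}

In this section we attach a vector to each field, and we reduce Theorem~\ref{thm:multiplicity} to the assertion that these vectors do not cluster. We write $\rd(K):=|\Disc(K)|^{1/[K:\Q]}$ and $G_\Q:=\Gal(\Qbar/\Q)$.

Fix a finite group $G\leq\mathrm{GL}_m(\Z)$. Choose a $G$-invariant inner product on $\mathbb{R}^m$, and extend it to a Hermitian inner product on $\mathbb{C}^m$, with norm $|\cdot|$. Let $N$ be squarefree, and let $\rho\colon G_\Q\to G$ be a continuous homomorphism that is unramified at the primes not dividing $N$. Let $K_\rho$ be the fixed field of its kernel.

The rule $x\mapsto\rho(\sigma)\sigma(x)$ defines a semilinear action of $G_\Q$ on $\Qbar^m$, which we call the \emph{twisted action}. Set
\[
L_\rho:=\{x\in\cO_{K_\rho}^m:\sigma(x)=\rho(\sigma)^{-1}x\text{ for all }\sigma\in G_\Q\}.
\]
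By Galois descent, if a subspace $T\subseteq\Qbar^m$ is stable under the twisted action, then a $\Z$-basis of $T\cap L_\rho$ is a $\Qbar$-basis of $T$. In particular, $L_\rho$ has rank $m$. Complex conjugation acts on $L_\rho$ through an element of $G$, so the inner product is real on $L_\rho$. Thus $L_\rho$ is a Euclidean lattice, and a sublattice with basis $v_1,\dots,v_r$ has covolume $|v_1\wedge\dots\wedge v_r|$.

\begin{lemma}\label{lem:global}
Let $x$ be a shortest nonzero vector of $L_\rho$.
\begin{enumerate}[(i)]
\item We have $\rd(K_\rho)\leq|G|N$, and the $\cO_{K_\rho}$-span of $L_\rho$ contains $|G|N\Z^m$.
\item We have $1\ll_G|x|\ll_GN$.
\item If $\rho$ is surjective and $G$ acts irreducibly on $\Q^m$, then the coordinates of $x$ generate $K_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $K=K_\rho$. At a prime $\mathfrak P$ with ramification index $e$, the different of $K$ has valuation at most $e-1+v_{\mathfrak P}(e)$. The different therefore divides $|G|N$, which bounds $\rd(K)$. Let $\{\alpha_i\}$ be an integral basis of $K$ and $\{\beta_i\}$ its dual under the trace form, so that each $|G|N\beta_i$ is integral. For $v\in\Z^m$, the vectors
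\[
u_i:=\sum_{\sigma\in\Gal(K/\Q)}\sigma(\alpha_i)\rho(\sigma)v
\]
lie in $L_\rho$. The sum $\sum_i\beta_i\sigma(\alpha_i)$ is $1$ if $\sigma=1$ and $0$ otherwise, so $v=\sum_i\beta_iu_i$. This proves (i).

By (i), the determinant $\Delta$ of a basis of $L_\rho$ divides $(|G|N)^m$. Its conjugates lie in $\{\pm\Delta\}$, so $|\Delta|\leq(|G|N)^m$, and Minkowski's theorem gives $|x|\ll_GN$. A nonzero coordinate of $x$ is an algebraic integer whose conjugates are all $O_G(|x|)$, so $|x|\gg_G1$.

For (iii), the coordinates of $x$ generate a subfield of $K$ that is Galois over $\Q$. The corresponding normal subgroup of $G$ fixes $x$, and hence fixes a nonzero vector of $\Q^m$. Its fixed space is $G$-stable, so is all of $\Q^m$, and the subgroup is trivial.
\end{proof}

At a ramified prime, $L_\rho$ is cut out by congruences. It will be essential that the linear forms in these congruences come from a finite list that does not depend on $\rho$ or $N$. For each $g\in G$, fix a basis $y_{g,1},\dots,y_{g,m}$ of the linear forms on $\Qbar^m$ that diagonalizes $g$ and has coefficients in $\Z[\zeta_{|G|}]$. Let $N_0$ be a positive integer divisible by $|G|$ and by the determinants of all of these bases.

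\begin{lemma}\label{lem:local}
Let $p\nmid N_0$ be prime, fix an embedding $\Qbar\hookrightarrow\Qbar_p$, and let $\cO$ be the valuation ring of $\Qbar_p$. There are $g\in G$ and $\eta_1,\dots,\eta_m\in p^{\Q}\cap(p^{-1},1]$ such that
\[
\cO L_\rho=\{x\in\Qbar_p^m:|y_{g,j}(x)|_p\leq\eta_j\text{ for }1\leq j\leq m\}.
\]
If $p\nmid N$, then every $\eta_j$ equals $1$.
\end{lemma}

\begin{proof}
Let $R$ and $R'$ be the rings of integers of $\Q_p^{\mathrm{ur}}$ and $K_\rho\Q_p^{\mathrm{ur}}$. The ring $\cO_{K_\rho}\otimes R$ is a product of copies of $R'$, which $\Gal(K_\rho/\Q)$ permutes transitively with the inertia group as stabilizer. Taking invariants commutes with flat base change. Hence $RL_\rho$ is the set of vectors in $(R')^m$ fixed by the twisted action of inertia.

Since $p\nmid|G|$, we have $R'=R[\pi]$ with $\pi^e=p$. Inertia is generated by an element $\sigma$ with $\sigma(\pi)=\zeta\pi$, where $\zeta$ is a primitive $e$-th root of unity. Put $g=\rho(\sigma)^{-1}$, and write $y_{g,j}\circ g=\zeta^{a_j}y_{g,j}$ with $0\leq a_j<e$. The forms $y_{g,j}$ are a system of coordinates on $R^m$. A vector $x\in(R')^m$ is fixed exactly when $\sigma(y_{g,j}(x))=\zeta^{a_j}y_{g,j}(x)$ for every $j$, that is, when $y_{g,j}(x)\in\pi^{a_j}R$. We take $\eta_j=p^{-a_j/e}$.
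\end{proof}

Let $\mathcal S_G(N)\subset\Qbar^m$ be the set of all shortest nonzero vectors of all of the lattices $L_\rho$, as $\rho$ ranges over the homomorphisms unramified outside $N$. This set is finite by Hermite's theorem. Our main technical result is the following.

\begin{theorem}\label{thm:cluster}
Let $\delta>0$ and let $N$ be squarefree. If $\mathcal C\subseteq\mathcal S_G(N)$ satisfies $|x-x'|\leq N^{-\delta}|x|$ for all $x,x'\in\mathcal C$, then $\#\mathcal C\ll_{G,\delta}1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:multiplicity}, assuming Theorem~\ref{thm:cluster}]
We may suppose that $N$ is squarefree. By Lemma~\ref{lem:global}(ii), the set $\mathcal S_G(N)$ meets $O_G(\log2N)$ dyadic shells $H\leq|x|<2H$ in $\mathbb{C}^m$. Each shell is covered by $O_m(N^{2m\delta})$ sets of diameter at most $N^{-\delta}H$. As $\delta$ is arbitrary, Theorem~\ref{thm:cluster} gives $\#\mathcal S_G(N)\ll_{G,\epsilon}N^\epsilon$. When $G$ is irreducible over $\Q$, Lemma~\ref{lem:global}(iii) gives the same bound for the number of Galois extensions of $\Q$ with group $G$ that are unramified outside $N$.

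An arbitrary finite group has finitely many irreducible rational representations. Each preserves a lattice, and their kernels intersect trivially. A Galois field with this group is therefore the compositum of boundedly many fields of the kind just counted, so there are $O(N^\epsilon)$ such fields unramified outside $N$. The theorem follows on passing to normal closures, which ramify at the same primes and have group contained in $S_n$.
\end{proof}

To prove Theorem~\ref{thm:cluster}, we regard $s+1$ members of a cluster as a single algebraic point and apply Vojta's inequality. Their closeness contributes about $s\delta\log N$ to the canonical height on a suitable blowup. By contrast, their field of definition has root discriminant $O_{G,s}(N)$, with an exponent independent of $s$. The sizes of the vectors work against us, by an amount that also grows with $s$. Because the vectors are shortest, however, this loss is repaid by the congruences of Lemma~\ref{lem:local}, and this remains true on any subvariety in which the point may lie.

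\section{Vojta's inequality and Jacobian determinants}\label{sec:vojta}

For a place $w$ of a number field $E$, we normalize $|\cdot|_w$ to extend one of the usual absolute values on $\Q$, and we put $n_w:=[E_w:\Q_w]/[E:\Q]$. All heights are absolute and logarithmic. In particular, a point $P=(P_i)$ of affine space has height $h(P)=\sum_wn_w\max_i\log^+|P_i|_w$.

The following is the case of \cite[Conjecture 2.3]{Vojta} in which the divisor is empty. It is contained in \cite[Theorem A]{OAI}, which is restated as \cite[Theorem 2.2]{EC}.

\begin{theorem}[Vojta's inequality]\label{thm:vojta}
Let $W$ be a smooth, projective, geometrically integral variety over a number field $k_0$, with canonical bundle $K_W$ and an ample line bundle $A$. Let $\kappa\geq1$ and $\epsilon>0$. There is a proper closed subset $Z\subset W$ such that
\[
h_{K_W}(P)\leq\log\rd(k_0(P))+\epsilon h_A(P)+O(1)
\]
for all $P\in(W\setminus Z)(\Qbar)$ with $[k_0(P):k_0]\leq\kappa$.
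\end{theorem}

We recast this in a form that makes no reference to a smooth model. Let $V$ be a geometrically integral closed subvariety of an affine space over $k_0$, of dimension $\nu\geq1$, and let $\Phi\subset k_0(V)$ be finite. Let $E\supseteq k_0$ be a number field, let $P\in V(E)$ be a smooth point at which every member of $\Phi$ is regular, and let $\tau\in\bigwedge^\nu T_PV$ be nonzero and defined over $E$. For a place $w$ of $E$, define
\begin{equation}\label{eqn:norm}
\|\tau\|_w:=\sup\ |(df_1\wedge\dots\wedge df_\nu)(\tau)|_w\cdot\frac{\min_j\eta_j}{\eta_1\cdots\eta_\nu}.
\end{equation}
The supremum runs over all $f_1,\dots,f_\nu\in\Phi$ and $\eta_1,\dots,\eta_\nu\in(0,1]$ such that $|f_j(P)|_w\leq\eta_j$ for each $j$. It is $0$ if there is no such choice.

\begin{lemma}\label{lem:jacobian}
Given $V$, $\Phi$, $\kappa\geq1$, and $\epsilon>0$, there are a nonempty open set $U\subseteq V$ and a constant $C$ such that
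\[
\sum_wn_w\log\|\tau\|_w\leq\log\rd(E)+\epsilon h(P)+C
\]
whenever $[E:k_0]\leq\kappa$, $P\in U(E)$, and $\tau$ is as above.
\end{lemma}

\begin{proof}
Constant functions contribute nothing to \eqref{eqn:norm}, so we discard them. By resolution of singularities, there is a smooth projective variety $W$ over $k_0$, birational to $V$, on which each member of $\Phi$ and each quotient of two members is a morphism to $\mathbb{P}^1$. Let $U$ be a common nonempty open subset of $V$ and $W$ on which the members of $\Phi$ have neither zeros nor poles. Give $K_W$ a locally bounded adelic metric as in \cite[\S2.7]{BG}, and write $\|\cdot\|'_w$ for both this metric and its dual. Then
\begin{equation}\label{eqn:canonical}
h_{K_W}(P)=\sum_wn_w\log\|\tau\|'_w+O(1).
\end{equation}

Let $f_1,\dots,f_\nu\in\Phi$, and suppose that the form
\[
\omega:=\frac{df_1\wedge\dots\wedge df_\nu}{f_2\cdots f_\nu}=f_1\cdot\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_\nu}{f_\nu}
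\]
is nonzero. At the generic point of a prime divisor of $W$ with local equation $t$, write $f_j=u_jt^{a_j}$ with $u_j$ a unit. Since $df_j/f_j=du_j/u_j+a_j\,dt/t$, the wedge product on the right has at most a simple pole, and it has no pole if every $a_j$ is $0$. Thus $\omega$ is regular along the divisor if $a_1\geq a_j\geq0$ for all $j$. Writing $(f)_\infty$ for the polar divisor of $f$, we conclude that
\[
\mathrm{div}(\omega)+a\sum_j\big((f_j)_\infty+(f_1/f_j)_\infty\big)
\]
is effective for some integer $a\geq0$.

Because $f_j$ and $f_1/f_j$ are morphisms to $\mathbb{P}^1$, a Weil function for this divisor is
\[
-\log\|\omega\|'_w+a\sum_j\big(\log^+|f_j|_w+\log^+|f_1/f_j|_w\big).
\]
Effectivity implies that it is bounded below by $-c_v$, where $c_v$ depends only on the place $v$ of $k_0$ below $w$ and vanishes for all but finitely many $v$. As $\Phi$ is finite, we may use the same constants for every tuple. Hence
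\begin{equation}\label{eqn:omega}
\|\omega(P)\|'_w\leq e^{c_v}\qquad\text{if }|f_1(P)|_w\leq|f_j(P)|_w\leq1\text{ for all }j.
\end{equation}

Now take any admissible choice in \eqref{eqn:norm}, and reorder it so that $|f_1(P)|_w$ is smallest. By \eqref{eqn:omega},
\[
|(df_1\wedge\dots\wedge df_\nu)(\tau)|_w\leq e^{c_v}\|\tau\|'_w\,\eta_2\cdots\eta_\nu.
\]
It follows that $\|\tau\|_w\leq e^{c_v}\|\tau\|'_w$. By \eqref{eqn:canonical}, the sum in the lemma is at most $h_{K_W}(P)+O(1)$. For any ample $A$ on $W$, we have $h_A(P)\ll h(P)+1$ on $U$. Since $\rd(k_0(P))\leq\rd(E)$, the lemma follows from Theorem~\ref{thm:vojta}, applied with a smaller $\epsilon$, after removing the exceptional set from $U$.
\end{proof}

\section{Clusters of shortest vectors}\label{sec:cluster}

We now prove Theorem~\ref{thm:cluster}. To avoid the exceptional set in Lemma~\ref{lem:jacobian}, we let the points determine the variety. Call a sequence of points of an irreducible variety \emph{generic} if each proper closed subset contains only finitely many of its terms.

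\begin{lemma}\label{lem:generic}
Let $\mathcal C_1,\mathcal C_2,\dots$ be finite subsets of $\Qbar^m$ whose sizes tend to infinity, and let $s\geq0$. After passing to a subsequence, there are points $P_t\in\mathcal C_t^{s+1}$ that form a generic sequence in an irreducible variety $V\subseteq(\mathbb{A}^m)^{s+1}$ over $\Qbar$ with $\dim V\geq s+1$.
\end{lemma}

\begin{proof}
Enumerate the nonzero polynomials in $s+1$ variables over $\Qbar$ as $F_1,F_2,\dots$. After passing to a subsequence, some fixed coordinate $u$ on $\mathbb{A}^m$ takes more than $\deg(F_1\cdots F_t)$ values on $\mathcal C_t$ for every $t$. We may then choose $P_t=(x_0,\dots,x_s)\in\mathcal C_t^{s+1}$ so that $F_1\cdots F_t$ does not vanish at $(u(x_0),\dots,u(x_s))$.

Let $V$ be minimal among the closed sets that contain $P_t$ for infinitely many $t$, and keep only these $t$. By minimality, $V$ is irreducible and the sequence is generic. By the choice of $P_t$, the $s+1$ copies of $u$ are algebraically independent on $V$.
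\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Suppose that there are sets $\mathcal C_t\subseteq\mathcal S_G(N_t)$ as in the theorem with $\#\mathcal C_t\to\infty$. Since each $\mathcal S_G(N)$ is finite, $N_t\to\infty$. Fix an integer $s$ such that
\begin{equation}\label{eqn:s}
\delta(s-m)>2m+3.
\end{equation}
Let $V$ and $P_t$ be given by Lemma~\ref{lem:generic}, put $\nu=\dim V$, and choose a number field $k_0\ni\zeta_{|G|}$ over which $V$ is defined. From now on, implied constants may depend on anything except $t$.

Write $z_0,\dots,z_s$ for the projections $V\to\mathbb{A}^m$, and $z_{i,j}$ for their coordinates. Let $\Phi$ consist of all of the functions
\[
z_{i,j},\qquad\frac1{z_{0,l}},\qquad y_{g,j}(z_i),\qquad\frac{(z_i-gz_0)_j}{z_{0,l}},
\]
where $0\leq i\leq s$, $1\leq j,l\leq m$, $g\in G$, and $z_{0,l}$ is not identically zero on $V$.

Take $t$ large. Write $N=N_t$ and $P=P_t=(x_0,\dots,x_s)$, where $x_i$ is a shortest vector of $L_{\rho_i}$, and put $E=k_0K_{\rho_0}\cdots K_{\rho_s}$. Then $[E:k_0]\leq|G|^{s+1}$. Lemma~\ref{lem:global}(i), applied to $\rho_0\oplus\dots\oplus\rho_s$, gives $\rd(E)\ll N$. The coordinates of $P$ are algebraic integers whose conjugates are $O(N)$, so $h(P)\leq\log N+O(1)$. As the sequence is generic, Lemma~\ref{lem:jacobian} with $\epsilon=1$ shows that
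\begin{equation}\label{eqn:upper}
\sum_wn_w\log\|\tau\|_w\leq2\log N+O(1)
\end{equation}
for every nonzero $\tau\in\bigwedge^\nu T_PV$ defined over $E$. We will choose $\tau$ and bound the left side from below.

\emph{Step 1) The tangent lattice.} Only finitely many varieties have the form $g\sigma(V)$ with $g\in G^{s+1}$ and $\sigma\in G_\Q$. They all have dimension $\nu$, so for large $t$ the only one containing $P$ is $V$. The twisted action attached to $\rho_0\oplus\dots\oplus\rho_s$ fixes $P$ and permutes these varieties. It therefore preserves $V$, and hence $T_PV$.

Choose $I\subseteq\{1,\dots,m\}$ so that $\{z_{0,j}\}_{j\in I}$ is a transcendence basis of the subfield of $k_0(V)$ generated by the coordinates of $z_0$. For large $t$, the differentials $dz_{0,j}$ with $j\in I$ are independent on $T_PV$, and their common kernel is
\[
T':=\{(v_0,\dots,v_s)\in T_PV:v_0=0\}.
\]
This space has dimension $r:=\nu-|I|\geq s+1-m$, and it is stable under the twisted action. Consequently
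\[
\Lambda:=T'\cap L,\qquad\text{where }L:=L_{\rho_1}\oplus\dots\oplus L_{\rho_s},
\]
is a primitive sublattice of $L$ of rank $r$. Let $\tau'$ generate $\bigwedge^r\Lambda$. Since $\Lambda$ is primitive, $\tau'$ is part of a $\Z$-basis of $\bigwedge^rL$. Since each $x_i$ is shortest, every nonzero vector of the orthogonal sum $L$ has length at least $\min_i|x_i|\gg|x_0|$. Minkowski's theorem, applied to $\Lambda$, gives
\begin{equation}\label{eqn:covolume}
|\tau'|\gg|x_0|^r.
\end{equation}

Define $\tau\in\bigwedge^\nu T_PV$ by requiring that $(\bigwedge_{j\in I}dz_{0,j}\wedge\theta)(\tau)=\theta(\tau')$ for every alternating $r$-form $\theta$ on $T_PV$. It is nonzero and defined over $E$. Define $\|\tau'\|_w$ by \eqref{eqn:norm} with $r$ in place of $\nu$. Any admissible choice of $r$ functions for $\tau'$ extends to one for $\tau$: for each $j\in I$, adjoin whichever of $z_{0,j}$ and $1/z_{0,j}$ has absolute value at most $1$ at $P$, with $\eta=1$. This shows that
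\[
\|\tau\|_w\geq\|\tau'\|_w\prod_{j\in I}\max(1,|z_{0,j}(P)|_w)^{-2}.
\]
Summing over $w$, we obtain
\begin{equation}\label{eqn:base}
\sum_wn_w\log\|\tau\|_w\geq\sum_wn_w\log\|\tau'\|_w-2m\log N-O(1).
\end{equation}

\emph{Step 2) The finite places.} Let $w\mid p$ be induced by an embedding $\Qbar\hookrightarrow\Qbar_p$, and let $\cO$ be as in Lemma~\ref{lem:local}. Then $\tau'$ is part of an $\cO$-basis of $\bigwedge^r\cO L$.

Suppose first that $p\nmid N_0$. By Lemma~\ref{lem:local}, the module $\cO L$ is defined by inequalities $|y_{g_i,j}(v_i)|_p\leq\eta_{i,j}$, where $1\leq i\leq s$ and $1\leq j\leq m$. After dividing each of these linear forms by a scalar of absolute value $\eta_{i,j}$, we obtain a system of coordinates on $\cO L$. In these coordinates, some Pl\"ucker coordinate of $\tau'$ is a unit. That is, there is a set $J$ of $r$ pairs $(i,j)$ such that
\[
\Big|\Big(\bigwedge_{(i,j)\in J}d\,y_{g_i,j}(z_i)\Big)(\tau')\Big|_w=\prod_{(i,j)\in J}\eta_{i,j}.
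\]
Moreover $|y_{g_i,j}(x_i)|_w\leq\eta_{i,j}$, because $x_i\in L_{\rho_i}$. This choice is thus admissible in \eqref{eqn:norm}, and so $\|\tau'\|_w\geq\min\eta_{i,j}$. The minimum is at least $1/p$, and it equals $1$ unless $p\mid N$.

Suppose next that $p\mid N_0$. By Lemma~\ref{lem:global}(i), the module $\cO L$ contains $a\cO^{ms}$ with $a=p|G|$. Hence some Pl\"ucker coordinate of $\tau'$ in the standard basis has absolute value at least $|a|_p^r$. Using the functions $z_{i,j}$ with $\eta=1$, we get $\|\tau'\|_w\geq|a|_p^r$. As $N_0$ is fixed, the two cases together give
\begin{equation}\label{eqn:finite}
\sum_{w\nmid\infty}n_w\log\|\tau'\|_w\geq-\log N-O(1).
\end{equation}

\emph{Step 3) The infinite places.} Let $w\mid\infty$, and choose $\sigma\in G_\Q$ with $|\alpha|_w=|\sigma(\alpha)|$ for all $\alpha\in E$. Since $|\sigma(x_0)|=|x_0|$, there is an $l$ with $|z_{0,l}(P)|_w\asymp|x_0|$. Put $g_i=\rho_i(\sigma)^{-1}\rho_0(\sigma)$ and
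\[
f_{i,j}:=\frac{(z_i-g_iz_0)_j}{z_{0,l}}\in\Phi\qquad(1\leq i\leq s,\ 1\leq j\leq m).
\]
We have $\sigma(x_i-g_ix_0)=\rho_i(\sigma)^{-1}(x_i-x_0)$, and this vector has norm at most $N^{-\delta}|x_0|$. Thus $|f_{i,j}(P)|_w\leq\eta$ for some $\eta\asymp N^{-\delta}$, and $\eta\leq1$ for large $t$.

On $T'$ we have $df_{i,j}=dz_{i,j}/z_{0,l}(P)$. The vector $\sigma(\tau')$ is the image of $\tau'$ under the isometry $\bigoplus_i\rho_i(\sigma)^{-1}$. By \eqref{eqn:covolume}, one of its Pl\"ucker coordinates has absolute value $\gg|x_0|^r$. Hence there is a set $J$ of $r$ pairs with $|(\bigwedge_Jdf_{i,j})(\tau')|_w\gg1$, and so $\|\tau'\|_w\gg\eta^{1-r}$. The weights of the infinite places sum to $1$, and $r-1\geq s-m$, so
\begin{equation}\label{eqn:infinite}
\sum_{w\mid\infty}n_w\log\|\tau'\|_w\geq\delta(s-m)\log N-O(1).
\end{equation}

Combining \eqref{eqn:upper}, \eqref{eqn:base}, \eqref{eqn:finite}, and \eqref{eqn:infinite}, we find that
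\[
\delta(s-m)\log N\leq(2m+3)\log N+O(1).
\]
Since $N\to\infty$, this contradicts \eqref{eqn:s}.
\end{proof}

This completes the proof of Theorem~\ref{thm:multiplicity}.

\section{The proof of Theorems \ref{thm:tail} and \ref{thm:galois}}\label{sec:proofs}

We first treat one group at a time. We then sum over groups using Theorem~\ref{thm:uniform}, whose proof in \S\ref{sec:uniform} is independent of the rest of the paper.

\subsection{A fixed Galois group}

\begin{proof}[Proof of Corollary~\ref{cor:malle}]
For (i), let $K\in\cF_{n,k}(X;G)$, and let $\mathfrak f$ be the product of the primes of $k$ that ramify in $K$ and do not divide $|G|$. Each such prime is tame, so it divides the relative discriminant to the power $\ind(g)$, where $g\neq1$ generates inertia. Hence $\mathrm{Nm}(\mathfrak f)\leq X^{1/\ind(G)}$, and there are $O_{d,\epsilon}(X^{1/\ind(G)+\epsilon})$ choices for $\mathfrak f$. The field $K$ has degree $dn$ over $\Q$ and is unramified outside the integer $|G|\cdot|\Disc(k)|\cdot\mathrm{Nm}(\mathfrak f)\leq|G|X^2$. By Theorem~\ref{thm:multiplicity}, each $\mathfrak f$ arises from $O_{d,n,\epsilon}(X^\epsilon)$ fields.

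For (ii), there are $|\Cl(k)[\ell]|$ characters of $\Cl(k)$ with order dividing $\ell$. Each cuts out an unramified cyclic extension of $k$ of degree at most $\ell$, and each extension arises from at most $\ell$ characters. We apply Theorem~\ref{thm:multiplicity} with $N=|\Disc(k)|$.

For (iii), the elements of index $\ind(G)$ generate an abelian normal subgroup $T$. If $G$ is abelian, the result is due to Wright \cite{Wright}. Otherwise, by \cite[Theorem 1.11]{ALOWW}, the asymptotic holds provided that some $G$-extension of $k$ exists and
\[
\sum_\pi|H^1_{\mathrm{ur}}(k,T(\pi))|\ll X^\theta\qquad\text{for some }\theta<1/\ind(G).
\]
Here $\pi$ runs over the surjections $\Gal(\Qbar/k)\to G/T$ that arise from members of $\cF_{n,k}(X;G)$, the module $T(\pi)$ is $T$ with the resulting conjugation action, and $H^1_{\mathrm{ur}}$ consists of the unramified classes.

A prime not dividing $|G|$ at which $\pi$ ramifies has inertia generator outside $T$, and hence of index at least $\ind(G)+1$. As in (i), the sum therefore has $O(X^{1/(\ind(G)+1)+\epsilon})$ terms. The field $F$ cut out by $\pi$ has discriminant $O(X^{O(1)})$. By inflation and restriction, each term is $\ll|\mathrm{Hom}(\Cl(F),T)|$, which is $O(X^\epsilon)$ by (ii). The required bound follows.
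\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
In the regular representation, an element of order $e$ has index $|G|(1-1/e)$. Thus $\ind(G)=|G|(p-1)/p$, and Corollary~\ref{cor:malle}(i) applies.
\end{proof}

\subsection{Summing over groups}

A group of order $n$ has at most $n^{\log_2n}$ subgroups, since each is generated by at most $\log_2n$ elements. This bounds the number of extensions with a given normal closure.

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Put $n_1=\max(n_0,n^4)$. By the weaker form of Theorem~\ref{thm:uniform}, at most $X^{1/n}$ of the extensions have normal closure of degree at least $n_1$. There are finitely many groups $G$ with $n\leq|G|<n_1$. For each of them, $|G|(p-1)/p$ is an integer that is at least $n/2$, and so at least $\lceil n/2\rceil$. Theorem~\ref{thm:galois} now gives the upper bound.

Wright \cite{Wright} proved that $\#\cF_k(X;A)\gg_{k,A}X^{2/|A|}$ for large $X$ whenever $A$ is abelian of even order. Taking $|A|=2\lceil n/2\rceil$ gives the lower bound.
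\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sextic}]
By Theorem~\ref{thm:tail}, the groups of order at least $7$ contribute $O_\epsilon(X^{1/4+\epsilon})$ to either count. The only smaller nonabelian group is $S_3$, and each $S_3$-sextic is the normal closure of exactly three non-Galois fields. Finally, $\#\cF_\Q(X;S_3)\sim cX^{1/3}$ for some $c>0$ by \cite{BF,BW}.
\end{proof}

\section{Bounds without Vojta's inequality}\label{sec:uniform}

It remains to prove Theorem~\ref{thm:uniform}. Like \cite{LO}, we build up a Galois extension through minimal normal subgroups. We do not fix the Galois group in advance, however, and so we need no bound on the number of finite groups. All implied constants in this section are absolute.

Let $d=[k:\Q]$, let $K/k$ be Galois of degree $n\geq2$ with $|\Disc(K)|\leq X$, and put $Y=X^{1/n}$. Every intermediate field $F$ satisfies $|\Disc(F)|\leq Y^{[F:k]}$. Minkowski's bound gives $\rd(K)\geq3/2$, so we may assume that
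\begin{equation}\label{eqn:minkowski}
Y\geq(3/2)^d.
\end{equation}
Thus any factor $e^{O(da)}$ may be written as $Y^{O(a)}$.

Let $S$ be the set of finite primes of $k$ that ramify in $K$. Each divides the relative discriminant to the power at least $n/2$, so their product has norm at most $Y^2$. Hence $|S|\leq2\log_2Y$, and there are at most $\zeta(2)^dY^4=Y^{O(1)}$ choices for $S$. We fix one.

\subsection{Abelian minimal normal subgroups}

\begin{lemma}\label{lem:abelian}
Let $L/k$ be Galois with group $Q$, unramified at the finite primes outside $S$, and with $|\Disc(L)|\leq Y^{|Q|}$. Let $q$ be a power of a prime $p$, with $q|Q|\leq n$. Consider the Galois extensions $L'/k$ that contain $L$, are unramified at the finite primes outside $S$, and for which $\Gal(L'/L)$ is a minimal normal subgroup of $\Gal(L'/k)$ of order $q$. Their number is at most
\[
Y^{\frac34\min(q,|Q|)+O((\log n)^3)}.
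\]
\end{lemma}

\begin{proof}
The group $M=\Gal(L'/L)$ is one of at most $|Q|$ simple $\mathbb{F}_p[Q]$-modules, and we fix it. Let $\Gamma$ be the Galois group of the maximal extension of $k$ unramified outside $S$ and the infinite places, and let $\Gamma_F$ be the subgroup fixing a field $F$. Then $L'$ is determined by an element of $\mathrm{Hom}_Q(\Gamma_L,M)$, and there is an exact sequence
\[
H^1(\Gamma,M)\xrightarrow{\mathrm{res}}\mathrm{Hom}_Q(\Gamma_L,M)\to H^2(Q,M).
\]
A group $P$ of order $p^a$ has a presentation with $a(a+1)/2$ relations, so $\dim H^2(P,\mathbb{F}_p)\leq a^2$. Restricting to a Sylow $p$-subgroup of $Q$ and filtering $M$ by trivial modules, we obtain $|H^2(Q,M)|\leq q^{(\log_2n)^2}$.

Let $B\leq H^1(\Gamma,M)$ consist of the classes that are locally trivial at $S$ and at infinity. By local duality and the local Euler characteristic formula, $B$ has index at most $q^{2|S|+2d}=Y^{O(\log n)}$. Choose a nonzero linear form $\lambda$ on $M$, and let $F\subseteq L$ be the fixed field of its stabilizer. Then $[F:k]\leq\min(q,|Q|)$.

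For $c\in B$, the map $\lambda\circ c$ restricts to an everywhere unramified character of $\Gamma_F$. This character determines $\mathrm{res}(c)$, because a $Q$-equivariant homomorphism with image in $\ker\lambda$ is zero. Therefore
\[
|\mathrm{res}(B)|\leq|\Cl(F)|\leq2\pi|\Disc(F)|^{3/4},
\]
where the last inequality is \cite[Lemma 3.1]{LO}. Multiplying these bounds and using \eqref{eqn:minkowski} proves the lemma.
\end{proof}

\subsection{Nonabelian minimal normal subgroups}

Here we need a version of the bound of Lemke Oliver and Thorne \cite{LOT} that is uniform in $k$. We follow their approach, with an explicit choice of invariants.

\begin{lemma}\label{lem:all-fields}
Let $m\geq2$ and assume \eqref{eqn:minkowski}. There are at most $Y^{O(m(\log m)^3)}$ extensions $E/k$ of degree $m$ with $|\Disc(E)|\leq Y^m$.
\end{lemma}

\begin{proof}
We first find a small basis, by an argument from \cite{BSTTTZ}. Let $\lambda_1\leq\dots\leq\lambda_{dm}$ be the successive minima of $\cO_E$ for the maximum of the archimedean absolute values, attained by $v_1,\dots,v_{dm}$. Let $\phi$ be a nonzero $\Q$-linear form on $E$ that kills $v_i$ for all $i<dm$. The matrix $(\phi(v_iv_j))$ is nonsingular, so there is a permutation $\pi$ with $\phi(v_iv_{\pi(i)})\neq0$ for all $i$. Then $\lambda_{dm}\leq\lambda_i\lambda_{\pi(i)}$ for all $i$. Multiplying over $i$ and applying Minkowski's second theorem gives $\lambda_{dm}\leq\rd(E)\leq Y^{1/d}$. From the $v_i$ we select a $k$-basis of $E$.

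Put $r=\lceil\log_2m\rceil$, and choose $A\subseteq\{0,1\}^r$ of size $m$. For $z_1,\dots,z_m\in\mathbb{A}^r$, consider the $mr$ polynomials
\[
F_{\alpha,l}:=\sum_{i=1}^mz_i^\alpha z_{i,l}^2\qquad(\alpha\in A,\ 1\leq l\leq r).
\]
Their Jacobian determinant $\mathcal J$ is nonzero. Indeed, by independence of characters, there are $z_i\in\{\pm1\}^r$ for which $(z_i^\alpha)_{\alpha,i}$ is invertible. At this point,
\[
z_{i,l'}\frac{\partial F_{\alpha,l}}{\partial z_{i,l'}}=(2\delta_{l,l'}+\alpha_{l'})z_i^\alpha.
\]
This matrix is a block diagonal matrix times $(z_i^\alpha)\otimes I_r$, and the block indexed by $\alpha$ has determinant $2^{r-1}(2+\sum_l\alpha_l)\neq0$.

Let $\xi_1,\dots,\xi_r$ be integer combinations of our $k$-basis, and let $z_1,\dots,z_m$ be the images of $(\xi_1,\dots,\xi_r)$ under the $k$-embeddings of $E$. We can arrange that $\mathcal J(z)\neq0$ using coefficients between $0$ and $\deg\mathcal J\leq mr(r+1)$. The $z_i$ are then distinct, so the $\xi_l$ generate $E/k$.

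Each $F_{\alpha,l}(z)$ lies in $\cO_k$ and has all conjugates bounded by $H=(mY^{1/d})^{O(r)}$. A nonzero element of $\cO_k$ has a conjugate of absolute value at least $1$, so comparing volumes shows that there are at most $(2H+1)^d$ such integers. By B\'ezout's theorem, each system of $mr$ values arises from at most $(r+2)^{mr}$ points with $\mathcal J\neq0$. The total is $(m^dY)^{O(mr^2)}=Y^{O(mr^3)}$.
\end{proof}

Let $\mu(n)$ be the least positive integer with the following property: whenever $|G|\leq n$ and $M$ is a nonabelian minimal normal subgroup of $G$, some subgroup of index at most $\mu(n)$ in $G$ does not contain $M$.

\begin{lemma}\label{lem:mu}
The Feit--Thompson theorem implies that $\mu(n)\leq2n^{2/3}$. The classification of finite simple groups implies that $\mu(n)\ll n^{3/7}$.
\end{lemma}

\begin{proof}
The first claim uses the counting argument of Brauer and Fowler. Let $b$ be the largest order of a centralizer $C_G(x)$ with $1\neq x\in M$. None of these centralizers contains $M$. By Feit--Thompson, $M$ contains an involution, and its $G$-class has some size $h\geq\max(2,|G|/b)$. If $x$ is the product of two involutions, then both invert $x$. Each $x\neq1$ in $M$ is thus a product of two members of the class in at most $b$ ways. Hence $h(h-1)\leq b|G|$, which gives $b^3\geq|G|/2$.

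For the second claim, write $M=T^r$ with $T$ simple. The normalizer of one factor has index $r$ in $G$, and it induces on that factor an almost simple group $A$ with $|G|\geq60^{r-1}|A|$. By the classification, $A$ has a core-free subgroup of index $O(|A|^{3/7})$; see \cite[\S4.4]{LO}. Its preimage does not contain $M$, and has index $\ll r|A|^{3/7}\ll|G|^{3/7}$ in $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}

A chief series of $\Gal(K/k)$ corresponds to a tower $k=K_0\subset\dots\subset K_t=K$ of Galois extensions of $k$, with $t\leq\log_2n$. There are at most $n^{\log_2n}$ choices for the sequence of degrees $q_i=[K_i:K_{i-1}]$. We fix it and choose the fields in turn.

If $\Gal(K_i/K_{i-1})$ is abelian, we apply Lemma~\ref{lem:abelian}. Put $w_i=\min(q_i,[K_{i-1}:k])$, so that $w_i\leq\sqrt n$. For $i<j$ we have $w_i^2w_j\leq n$, so at most one $w_i$ exceeds $n^{1/3}$. It follows that $\sum_iw_i\leq\sqrt n+n^{1/3}\log_2n$.

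If $M=\Gal(K_i/K_{i-1})$ is nonabelian, take a subgroup of $\Gal(K_i/k)$ of index at most $\mu(n)$ that does not contain $M$, and let $E$ be its fixed field. The core of this subgroup meets $M$ trivially, so $K_i=K_{i-1}\widetilde E$. By Lemma~\ref{lem:all-fields}, there are at most $Y^{O(\mu(n)(\log n)^3)}$ choices for $E$, and hence for $K_i$.

Finally, $K/k$ has at most $n^{\log_2n}$ subextensions. Altogether, the number of extensions whose normal closure has degree exactly $n$ and discriminant at most $X$ is at most
\[
Y^{\frac34\sqrt n+O((n^{1/3}+\mu(n))(\log n)^4)}.
\]
Let $\theta=1/4$ or $\theta=1/2$, according as we use the first or the second bound in Lemma~\ref{lem:mu}. Since $Y=X^{1/n}$, this number is at most $X^{\frac45n^{-\theta}}$ once $n$ exceeds an absolute constant. By \eqref{eqn:minkowski}, it is zero unless $X\geq(3/2)^n$. Summing over the degrees $j\geq n$, we find that
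\[
\#\cF^{\mathrm{nc}}_{k,\geq n}(X)\leq X^{n^{-\theta}}\sum_{j\geq n}(3/2)^{-j^{1-\theta}/5}.
\]
The sum is at most $1$ when $n$ exceeds an absolute constant, which proves the theorem. \qed

\end{document}
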